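\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathsf g}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\mult}{\operatorname{mult}}

\title{Anosov Hypersurfaces are Determined by their Symplectic Interiors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a closed orientable surface of genus at least two, and give $T^*M$ its Liouville form $\lambda$ and symplectic form $d\lambda$. A compact domain $W\subset T^*M$ is \emph{star-shaped} if its interior contains the zero-section and its boundary is smooth and transverse to the rays in the fibers. Then $\lambda$ is a contact form on $\p W$. Let $\mathcal M$ be the set of star-shaped domains whose Reeb flow is Anosov. The unit disk bundles of negatively curved metrics all lie in one component $\mathcal M^\circ$ of this set.

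Y.~Eliashberg and H.~Hofer \cite{EH} showed that the interior of a compact symplectic manifold need not determine its boundary. In contrast, D.~Burns and R.~Hind \cite[Theorem 3]{BH} proved that two domains in $\mathcal M^\circ$ with exact symplectomorphic interiors are symplectomorphic as closed domains. Their proof compares two flows which are both known beforehand to be Anosov.

Our aim is to remove every dynamical assumption on the second domain. We also remove the restriction to $\mathcal M^\circ$ and the exactness. For a diffeomorphism $f$ of $M$ write $f_\#$ for its cotangent lift, and for a closed $1$-form $\eta$ on $M$ write $W+\eta$ for the fiberwise translate of $W$.

\begin{theorem}\label{main}
Let $W_1\in\mathcal M$ and let $W_2$ be any star-shaped domain. If the interiors of $W_1$ and $W_2$ are symplectomorphic, then $W_2\in\mathcal M$ and the closed domains are symplectomorphic. More precisely,
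\[
W_2=\Psi\bigl(f_\#(W_1)+\eta\bigr)
\]
for a diffeomorphism $f$ of $M$, a closed $1$-form $\eta$ on $M$, and a smooth compactly supported Hamiltonian diffeomorphism $\Psi$ of $T^*M$. If the interiors are exact symplectomorphic, one can take $\eta=0$.
\end{theorem}

\begin{corollary}\label{riem}
Let $g_1$ be a Riemannian metric on $M$ with Anosov geodesic flow and let $g_2$ be any Riemannian metric on $M$. If their open unit disk bundles are symplectomorphic, then $g_1$ and $g_2$ are isometric.
\end{corollary}

To recover the boundary alone, the second domain need not be given inside $T^*M$.

\begin{theorem}\label{liouville}
Let $W_1\in\mathcal M$ and let $(W_2,\lambda_2)$ be any Liouville domain whose interior is symplectomorphic to that of $W_1$. Then the Reeb flow on $\p W_2$ is Anosov, and there is a diffeomorphism $F:\p W_1\to\p W_2$ with $F^*d\lambda_2=d\lambda$. If the interiors are exact symplectomorphic, one can arrange that $F^*\lambda_2=\lambda$.
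\end{theorem}

Both theorems follow from a statement about Reeb flows on the circle bundle $S^*M$. Throughout, closed orbits may be multiply covered, and the \emph{class} of a closed orbit is the free homotopy class of its projection to $M$. An Anosov Reeb flow on $S^*M$ has no closed orbit in the trivial class and exactly one in each other class $c$. Its period $\ell(c)$ defines the marked length spectrum. Put $\vol(\alpha)=\int|\alpha\wedge d\alpha|$.

\begin{theorem}\label{dyn}
Let $\alpha_1,\alpha_2$ be smooth contact forms on $S^*M$, and suppose that the Reeb flow of $\alpha_1$ is Anosov, with marked length spectrum $\ell$. Assume that
\begin{itemize}
\item[(a)] every nontrivial class $c$ contains a closed orbit of $\alpha_2$ of period $\ell(c)$;
\item[(b)] every hyperbolic closed orbit of $\alpha_2$ lies in a nontrivial class $c$, has period $\ell(c)$, and is the only hyperbolic closed orbit in $c$.
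\end{itemize}
Then $\vol(\alpha_2)\ge\vol(\alpha_1)$. If equality holds, then $F^*\alpha_2=\alpha_1$ for a smooth diffeomorphism $F$ of $S^*M$ which induces the identity on $\pi_1(M)$ up to conjugation.
\end{theorem}

The hypotheses allow any number of degenerate closed orbits and of tangencies between invariant manifolds. Symplectic homology need not see either, and most of our work goes into excluding them.

\begin{proof}[Proof of Corollary \ref{riem}]
By Theorem \ref{main}, $g_2$ is Anosov. After moving $g_1$ by a diffeomorphism, the two spectra satisfy $\ell_2(c)=\ell_1(c)+\int_c\eta$. Reversing $c$ preserves both lengths, so $\int_c\eta=0$. By a theorem of C.~Guillarmou, T.~Lefeuvre and G.~Paternain \cite{GLP}, Anosov surfaces with the same marked length spectrum are isometric.
\end{proof}

\subsection{Relations with earlier work}

When both flows are assumed Anosov, smooth conjugacy is due to Feldman and Ornstein \cite{FO} and de la Llave and Moriy\'on \cite{LM}; see also Gu and Shi \cite{GS}. Florio and Leguil \cite{FL} extend this to orbit equivalent basic sets of two contact Axiom~A flows. For two Anosov domains, the restriction to $\mathcal M^\circ$ in \cite{BH} can already be removed by combining these results with those of Ghys \cite{Gh} and of Giroux and Massot \cite{GM}. The new point here is that hyperbolicity of the second flow is a conclusion.

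Two results with an arbitrary competitor are close in spirit. The interior of a four-ball determines its boundary among Liouville domains; see the survey \cite{CG}. Cossarini and Sabourau \cite{CS}, extending work of Croke and Dairbekov \cite{CD}, show that an Anosov reversible Finsler metric has least area among reversible Finsler metrics whose marked length spectrum is at least as large. Theorem \ref{dyn} assumes more about closed orbits, but needs neither convexity nor symmetry, and it settles the case of equality.

Several ideas below are borrowed. Reading areas from periods goes back to Otal \cite{Ot}. Associating a measure on geodesics to an invariant measure of positive drift is due to Boyland \cite{Bo}. The passage from convergence of Lyapunov exponents to recurrence in a fixed Pesin block is modelled on Buzzi, Crovisier and Sarig \cite{BCS}. Our treatment of bounded tangent vectors is a version, with areas in place of distances, of an argument of T.~Fisher presented in \cite{Go}.

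\subsection{The limits of the result}

The translation in Theorem \ref{main} is needed. If $W$ is the disk bundle of a hyperbolic metric and $\eta$ is small and not exact, then $W+\eta$ lies in $\mathcal M$ and its spectrum is not symmetric under reversal of classes. So it cannot be obtained from $W$ by cotangent lifts and Hamiltonian diffeomorphisms.

In Theorem \ref{liouville} we do not claim that $F$ extends over the closed domains. Our proof uses plane topology and says nothing when $\dim M>2$.

\section{Technical lemmas}

\subsection{Closed orbits seen from the interior}

Let $W_1,W_2$ be as in Theorem \ref{liouville}, and let $\Phi$ be a symplectomorphism from the interior of $W_1$ to that of $W_2$. Use $\Phi$ to identify free homotopy classes. Up to an exact form, $\Phi^*\lambda_2-\lambda$ is the pull-back of a closed form $\eta$ on $M$. Write $\eta(c)=\int_c\eta$, and let $\ell_1$ be the marked length spectrum of $\p W_1$.

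The next lemma is the stability theorem of \cite{CFHW}, adapted to a non-exact map and a boundary which may be degenerate.

\begin{lemma}\label{floer}
The Reeb flow on $\p W_2$ satisfies (a) and (b) with $\ell_1(c)+\eta(c)$ in place of $\ell(c)$.
\end{lemma}

\begin{proof}
Let $W$ be a Liouville domain and $H$ a Hamiltonian compactly supported in its interior. Let $HF_c^{(a,b)}(H)$ be Floer homology over $\Z/2$ in the completion of $W$, for loops in the class $c$ with action $\int\lambda-\int H\,dt$ in $(a,b)$. For trivial $c$ we require $a>0$. Let $S_c^{(a,b)}(W)$ be the limit of these groups under monotone continuation as $H\to-\infty$; see \cite[Section 4]{BPS}.

We recall how it is computed. Let $r$ be the radial coordinate, equal to $1$ on $\p W$. Take $H=\beta(r)$, where $\beta$ is first a very negative constant, then convex, then strictly concave, and then zero. A Reeb orbit of period $T$ gives a circle of orbits in the concave part, whose action $A_\beta(T)$ increases with $T$. For steep $\beta$ no other orbits have action in the window. The set of periods is closed and nowhere dense. If $a,b$ lie outside it, deforming $\beta$ through a cofinal family with $A_\beta(T)\to T$ gives
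\[
S_c^{(a,b)}(W)\cong HF_c^{(A_\beta(a),A_\beta(b))}(\beta(r)),
\]
since no action crosses an end of the window. (Put $A_\beta(T)=T$ for $T\le0$.) So the group vanishes if $c$ has no orbit with period in $(a,b)$. It has dimension two if there is exactly one such orbit and that orbit is nondegenerate, because the local Floer homology of the circle is $H_*(S^1;\Z/2)$ \cite{CFHW}.

Suppose now that $c$ contains $n$ nondegenerate orbits of period $T$, and possibly other orbits. We claim that
\begin{equation}\label{visible}
\dim S_c^{(a,b)}(W)\ge 2n
\end{equation}
whenever $a<T<b$ are close enough to $T$ and are not periods. This is the usual crossing energy argument; compare \cite{CGG}. Fix $\beta$. The $n$ circles have disjoint closed $C^0$-neighbourhoods in the loop space containing no other orbits of $\beta(r)$. There is $\delta>0$ such that, for all small perturbations of $\beta(r)$, a Floer cylinder with a loop on the boundary of such a neighbourhood has energy at least $\delta$. Otherwise compactness would produce an orbit of $\beta(r)$ on that boundary. If $A_\beta(b)-A_\beta(a)<\delta$, the $n$ local complexes are therefore direct summands. This proves \eqref{visible}.

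Next,
\begin{equation}\label{shift}
S_c^{(a,b)}(W_1)\cong S_c^{(a+\eta(c),\,b+\eta(c))}(W_2).
\end{equation}
Indeed, let $H$ be supported inside $rW_1$, with $r<1$. The inclusion of $\Phi(rW_1)$ in the completion of $W_2$ is a homotopy equivalence, so $\Phi_*\lambda$ extends from $\Phi(rW_1)$ to a global primitive of the symplectic form. Choose almost complex structures which correspond under $\Phi$ and are of contact type along $r\p W_1$. By Stokes' theorem, as in \cite[Lemma 7.2]{AS}, the relevant Floer and continuation cylinders stay in $rW_1$ and in $\Phi(rW_1)$ respectively. Hence $\Phi$ identifies the complexes and the continuation maps, and it shifts actions by $\eta(c)$.

Apply \eqref{shift} to small windows. For nontrivial $c$, every window about $\ell_1(c)+\eta(c)$ contains a period of $\p W_2$ in the class $c$. These periods form a closed set, so (a) holds. By \eqref{visible}, a hyperbolic orbit must have a nontrivial class and this period, and there is at most one in each class. This is (b).
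\end{proof}

\subsection{Facts from hyperbolic dynamics}

From now until Section \ref{ext} we are in the setting of Theorem \ref{dyn}. Write $Y_i=(S^*M,\alpha_i)$ and $\vol_i=|\alpha_i\wedge d\alpha_i|$, and let $\phi,\psi$ be the Reeb flows on $Y_1,Y_2$. Put $V=\vol(\alpha_1)$ and $m=\vol_1/V$. The letter $C$ denotes positive constants which may change from line to line.

Write $M=\HH/\Gamma$, with $\HH$ the hyperbolic plane. Let $\tilde Y_i\to\HH$ be the pulled-back circle bundles, and let $\bar y\in\HH$ be the base point of $y\in \tilde Y_i$. Let $\cG$ be the annulus of oriented geodesics $o=(o^-,o^+)$ of $\HH$. Put $J(w,t)=\|D\phi^t|_{E^u(w)}\|$. We use the following facts about $\phi$.

\begin{itemize}
\item[(A1)] There is a $\Gamma$-equivariant orbit equivalence from the geodesic flow of $\HH$ to $\phi$ on $\tilde Y_1$ \cite{Gh}. Thus $\cG$ is the orbit space of $\phi$, and $d\alpha_1$ induces an area measure $L$ on it. The weak unstable and stable leaves are the level sets of $o^-$ and $o^+$. These foliations are $C^1$ \cite{HK}, so $\cG$ has $C^1$ product charts.
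\item[(A2)] For each $R$ there is $C$ such that, for $w\in\tilde Y_1$ and $t\ge0$, the geodesics passing within $R$ of $\bar w$ and afterwards within $R$ of $\overline{\phi^tw}$ have $L$-measure at most $C/J(w,t)$. This follows from the volume lemma of \cite{BR}, since the corresponding orbits are close to that of $w$ except on two end segments of bounded length.
\item[(A3)] The measure $m$ is ergodic, and measures on closed orbits are dense among invariant probability measures \cite{Si}. For each weak neighbourhood of $m$, the set of $w$ such that the empirical measure of $\phi^{[0,t]}w$ lies outside it has $m$-measure exponentially small in $t$ \cite{Ki}.
\end{itemize}

Choose a metric on $Y_2$ for which the Reeb field is a unit normal to $\xi=\ker\alpha_2$ and $d\alpha_2$ is the area form of $\xi$. Then $D\psi^t(y)$ and its inverse have the same norm. An ergodic measure of $\psi$ has exponents $\pm\chi$ on $\xi$, and is \emph{hyperbolic} if $\chi>0$.

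For a hyperbolic measure fix $0<\epsilon\ll\chi$. Given a splitting $\xi_y=E^u\oplus E^s$, put $a^{u}(y,t)=\log\|D\psi^t|_{E^{u}}\|$, and define $a^s$ likewise. The Pesin block $\Lambda_k$ is the set of $y$ having a splitting of angle at least $1/k$ with
\[
|a^u(y,t)-\chi t|\le k+\epsilon|t|,\qquad |a^s(y,t)+\chi t|\le k+\epsilon|t|\qquad(t\in\R).
\]
These sets are compact and their union has full measure. We use Pesin theory and Katok's closing lemma in the following form; see \cite{BP,Ka}, and \cite{LY} for closing orbits of flows. Constants depend on $k$.

\begin{itemize}
\item[(P1)] Points of $\Lambda_k$ have local stable and unstable manifolds of uniform size, varying continuously in the $C^1$ topology. The weak manifolds cut a small transverse disk in \emph{stable} and \emph{unstable curves}. For nearby points, curves of opposite kinds cross once, transversally. Two curves of the same kind are equal or disjoint, and their separation varies along them by a bounded factor.
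\item[(P2)] Suppose $y,\psi^ty\in\Lambda_k$, with $t$ large and $d(y,\psi^ty)$ small. Then a hyperbolic closed orbit $P$ shadows this segment, exponentially closely away from its ends. As $t\to\infty$ and $d(y,\psi^ty)\to0$, its period is $t+o(1)$, its unstable multiplier satisfies $\log\mult(P)=a^u(y,t)+O(1)$, and its initial point and local manifolds tend to those of $y$.
\end{itemize}

The last assertion of (P1) is the distortion estimate behind absolute continuity. It applies to whole arcs because transversals are one-dimensional: one iterates two arcs joining the curves until they are much longer than their distance apart, at which point their lengths are comparable.

\subsection{Comparing the two flows}

We do not yet know that orbits of $\psi$ follow geodesics, so we pair each point with every geodesic. Put
\[
Z=(\tilde Y_2\times\cG)/\Gamma,\qquad \psi^t(y,o)=(\psi^ty,o),\qquad \rho(y,o)=d(\bar y,o).
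\]
The function $\rho$ is proper on $Z$. Take the tangent vector to $o$ at the foot of the perpendicular from $\bar y$, and let $\Pi(y,o)\in\tilde Y_1$ correspond to it under (A1). Define a continuous additive cocycle $\tau$ by
\[
\Pi(\psi^tz)=\phi^{\tau(z,t)}\Pi(z).
\]
Both $\Pi$ and $\tau$ descend to $Z$. Projection onto a geodesic does not increase distances, and it contracts strongly far from the geodesic. Hence
\begin{equation}\label{proj}
|\tau(z,t)|\le C\,d(\bar y,\overline{\psi^ty})+C,\qquad\text{and}\qquad \tau(z,1)\to0\ \text{ as }\rho(z)\to\infty .
\end{equation}

For a bounded Borel function $f$ on $Y_1$ put $If(z)=\int_0^{\tau(z,1)}f(\phi^s\Pi z)\,ds$. The cocycle property gives
\begin{equation}\label{tele}
\int_0^T If(\psi^tz)\,dt=\int_0^{\tau(z,T)}f(\phi^s\Pi z)\,ds+O(1).
\end{equation}
If $f$ is continuous, then $If$ is continuous and vanishes at infinity.

An ergodic probability measure $\nu$ on $Z$ has \emph{speed} $v=\int\tau(z,1)\,d\nu$. We denote its projection to $Y_2$ by $\mu$. Suppose $v>0$. For almost every $(y,o)$ the feet of the perpendiculars tend to $o^\pm$ as $t\to\pm\infty$, and hence so do the points $\overline{\psi^ty}$. Thus $o=\g(y)$, where $\g(y)$ denotes the geodesic joining the two limits of the orbit of $y$, and $\mu$ determines $\nu$. Almost every orbit in $\tilde Y_2$ leaves all compact sets, so the lift of $\mu$ to $\tilde Y_2$ has the form $\hat\mu\times dt$ for a measure $\hat\mu$ on the set of orbits.

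We call $\nu$ a \emph{model of $m$} if $v>0$ and $\Pi z$ is generic for $m$ for $\nu$-almost every $z$.

When $\mu$ is hyperbolic, put $G_k=\{(y,o)\in Z: y\in\Lambda_k,\ \rho\le k\}$. A \emph{piece} is a compact subset of some $G_k$ of positive measure and sufficiently small diameter, together with a lift to $\tilde Y_2\times\cG$. Finitely many pieces cover $G_k$ up to a null set.

\begin{lemma}\label{speed}
Let $\nu$ be ergodic with $v>0$.
\begin{itemize}
\item[(i)] If $\mu$ is hyperbolic, then $v=1$. Moreover $\tau(z,t)-t=b(z)-b(\psi^tz)$ almost everywhere, for a measurable function $b$ which is essentially bounded on every $G_k$.
\item[(ii)] If $\nu$ is a model of $m$, then $\mu$ is hyperbolic and $\g_*\hat\mu=L/V$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $z$ and $\psi^tz$ lie in one piece, and that $t$ and $\tau(z,t)$ are large. Close the $\psi$-segment by (P2), and close the corresponding $\phi$-segment by the Anosov closing lemma. The two closed orbits have the same class, so by (b) they have the same period. Hence $|\tau(z,t)-t|\le1$, and so $v=1$.

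Compare any two visits of a typical orbit to a piece with a much later visit. This shows that $\tau(z,t)-t$ varies by at most $2$ over all visits. Let $b(z)$ be the upper limit of $\tau(z,t)-t$ as $t\to\infty$ through visits to one fixed piece. Then $b$ is finite and satisfies the identity. By ergodicity its essential oscillation on any piece is at most $2$.

(ii) By \eqref{tele} and the ergodic theorem, $\int If\,d\nu=v\int f\,dm$ for continuous $f$. Apply this to the sum of the $\Gamma$-translates of a function $f_0\in C_c(\tilde Y_1)$. Unfolding both sides and integrating first along orbits gives
\[
\int\Bigl(\int_{\g(y)}f_0\,ds\Bigr)d\hat\mu(y)=\frac vV\int_\cG\Bigl(\int_o f_0\,ds\Bigr)dL(o).
\]
So $\g_*\hat\mu=vL/V$. By (i), it remains to show that $\mu$ is hyperbolic.

If it is not, Ruelle's inequality shows that it has entropy zero. Fix a large $R$. For large $T$, Katok's entropy formula \cite{Ka} gives a set of measure at least $1/2$ which is covered by $e^{o(T)}$ Bowen balls of length $T$ and small fixed radius, and on which
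\[
\rho(z)\le R,\qquad \rho(\psi^Tz)\le R,\qquad \tau(z,T)\ge vT/2.
\]
Lift this set to a bounded fundamental domain. By (A2), the part in each Bowen ball has a $\g$-image of exponentially small $L$-measure. So the $L$-measure of the whole image tends to zero. This is impossible, because $\g$ sends $\mu$ on the fundamental domain to a probability measure absolutely continuous with respect to $L$.
\end{proof}

\begin{lemma}\label{limit}
Suppose that $T_n\to\infty$, that $\tau(z_n,T_n)/T_n\to1$, and that the segments $\phi^{[0,T_n]}\Pi z_n$ equidistribute to $m$. Then every vague limit of the empirical measures of $\psi^{[0,T_n]}z_n$ has mass one, and almost all its ergodic components are models of $m$. In particular, models of $m$ exist.
\end{lemma}

\begin{proof}
A vague limit $\nu_\infty$ is invariant and has mass at most one. By \eqref{tele}, $\int If\,d\nu_\infty=\int f\,dm$ for continuous $f$, and hence for bounded Borel $f$. Let $f$ be the indicator function of the invariant set of $m$-generic points. We obtain
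\[
\int f(\Pi z)\,\tau(z,1)\,d\nu_\infty(z)=1.
\]
The integral over an ergodic component is $1$ if that component is a model, by Lemma \ref{speed}, and is at most $0$ otherwise. The first assertion follows.

For the second, take closed $\phi$-orbits equidistributing to $m$. By (a) there are closed $\psi$-orbits with the same classes and periods. Pair a lift of each with the axis of its deck transformation. This gives segments as in the statement.
\end{proof}

\begin{lemma}\label{rect}
Let $\nu$ be a model of $m$. Project a piece along the flow to a small transverse disk $D\subset\tilde Y_2$. After removing a null set from the piece, the following holds for any four of its points $z_i=(y_i,o_i)$. The rectangle in $D$ bounded by the unstable curves of $z_1,z_2$ and the stable curves of $z_3,z_4$ has $d\alpha_2$-area
\[
L\bigl([o_1^-,o_2^-]\times[o_3^+,o_4^+]\bigr).
\]
\end{lemma}

\begin{proof}
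For $z,z'$ in the piece, consider the path in $D$ which follows the unstable curve from $z$ and then the stable curve to $z'$. Let $\theta_2(z,z')$ be the integral of $\alpha_2$ along it. Define $\theta_1(z,z')$ in the same way from $\alpha_1$ and $\Pi z,\Pi z'$, in a small disk transverse to $\phi$.

Strong stable and unstable manifolds are Legendrian. Hence, on the orbit through the corner of the path, $\theta_i(z,z')$ is the time from the strong unstable manifold of the first point to the strong stable manifold of the second.

Almost every $z$ returns to the piece arbitrarily close to itself, with $t$ and $\tau(z,t)$ arbitrarily large. Keep only such points, and take $z_1,\dots,z_r$ among them, with indices modulo $r$. Closing a return of $z_i$ gives $\gamma_i\in\Gamma$ and a point $p_i\in D$ over a hyperbolic closed orbit, with $\psi^{\ell(\gamma_i)}p_i=\gamma_ip_i$. The curves of $p_i$ approximate those of $z_i$, and the axis of $\gamma_i$ approximates $o_i$.

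The unstable curve of $p_i$ crosses the stable curve of $p_{i+1}$ transversally. The closed orbits and these heteroclinic orbits form a compact hyperbolic set. Follow each heteroclinic orbit for $n$ periods in each direction, and join the segments cyclically. The jumps are exponentially small in $n$. The shadowing lemma gives a hyperbolic closed orbit in the class of $\gamma_1^{2n}\cdots\gamma_r^{2n}$. Computing its period and using (b), we find
\[
\lim_{n\to\infty}\Bigl(\ell(\gamma_1^{2n}\cdots\gamma_r^{2n})-2n\sum_i\ell(\gamma_i)\Bigr)=\sum_i\theta_2(p_i,p_{i+1}).
\]
The same computation for $\phi$ expresses the left side through $\theta_1$ and the axes of the $\gamma_i$. Now let the returns tend to the $z_i$. By (P2), the difference $\Delta=\theta_2-\theta_1$ satisfies $\sum_i\Delta(z_i,z_{i+1})=0$.

The case $r=2$ shows that $\Delta$ is antisymmetric. The case $r=4$ then gives
\[
\Delta(z_1,z_3)-\Delta(z_2,z_3)+\Delta(z_2,z_4)-\Delta(z_1,z_4)=0.
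\]
The corresponding alternating sum of $\theta_i$ is the integral of $\alpha_i$ around the rectangle. Stokes' theorem finishes the proof.
\end{proof}

\section{Proofs of the theorems}

\subsection{Construction of a measurable conjugacy}

\begin{lemma}\label{volume}
If $\nu$ is a model of $m$, then $\mu\le\vol_2/V$.
\end{lemma}

\begin{proof}
Given $\delta>0$, choose a piece so small that, in Darboux coordinates on $D$, its unstable and stable curves have slope at most $\delta$ over the two axes. Let $A\subset D$ be the projection of a $\sigma$-compact subset of full measure on which Lemma \ref{rect} holds.

Neither $o^-$ nor $o^+$ is constant on $A$, since $\g_*\hat\mu=L/V$. By Lemma \ref{rect}, two points of $A$ with the same geodesic therefore have the same unstable curve and the same stable curve, and so are equal. In particular $A$ meets each orbit in $\tilde Y_2$ at most once.

Let $Q$ be a coordinate square. A rectangle formed from four points of $A\cap Q$ has area at most $(1+C\delta)\area(Q)$. By Lemma \ref{rect}, the same bound holds for the $L$-measure of the smallest product box containing $\g(A\cap Q)$. Hence
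\[
\hat\mu(A\cap Q)\le(1+C\delta)\area(Q)/V .
\]
As $Q$ is arbitrary, $\mu\le(1+C\delta)\vol_2/V$ on a flow box over $A$, a set of positive $\mu$-measure. Both measures are invariant and $\mu$ is ergodic, so the inequality holds everywhere. Let $\delta\to0$.
\end{proof}

Since models exist, $\vol(\alpha_2)\ge V$. This is the first assertion of Theorem \ref{dyn}.

Assume from now on that $\vol(\alpha_2)=V$. Then there is exactly one model $\nu$, and its projection is $\mu=\vol_2/V$. The symbols $\chi$, $G_k$ and $b$ will refer to it. The measurable map
\[
h(z)=\phi^{b(z)}\Pi(z)
\]
satisfies $h\psi^t=\phi^th$. Its values are almost surely generic for $m$, so $h_*\nu=m$.

\begin{lemma}\label{deriv}
There are constants $C_k$ such that, for almost every $z$ and every integer $n>0$ with $z,\psi^nz\in G_k$,
\[
|a^u(z,n)-\log J(hz,n)|\le C_k,\qquad |a^s(z,n)+\log J(hz,n)|\le C_k .
\]
Consequently $\chi=\int\log J(w,1)\,dm(w)$.
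\end{lemma}

\begin{proof}
Cover $G_k$, up to a null set, by finitely many pieces, and in each fix two points with different $o^+$. Let $z=(y,o)$ and $z'=(y',o')$ lie in one piece and on one local strong stable manifold. Apply Lemma \ref{rect} to them and the two fixed points. By (P1) the area of the rectangle is comparable to $d(y,y')$. So, in a product chart of $\cG$,
\begin{equation}\label{lip}
C^{-1}d(y,y')\le |o^--o'^-|\le C\,d(y,y').
\end{equation}

Fix $n$ and two pieces $X,X'$. The stable lamination is absolutely continuous and $\mu$ is a volume. So almost every $z\in X\cap\psi^{-n}X'$ is a limit of other points $z'$ of this set on its local strong stable manifold. Apply \eqref{lip} at times $0$ and $n$ and let $z'\to z$. The ratio of the distances in $Y_2$ tends to $e^{a^s(z,n)}$. The ratio in the two charts of $\cG$ tends to the stable derivative of the holonomy of $\phi$ between them. This is comparable to $J(hz,n)^{-1}$, because $\phi$ preserves area and $b$ is bounded on $G_k$. We have proved the second inequality.

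The first follows because $\psi$ preserves area and the angles at both ends are at least $1/k$. For the last assertion let $n\to\infty$.
\end{proof}

\subsection{From measurable to continuous}

The next lemma transfers the large deviation estimate for $\phi$ to $\psi$. It will give information about every orbit, because a set of points following a given orbit for a long time has a definite volume.

\begin{lemma}\label{tail}
There are $G=G_k$ and $C,\kappa>0$ such that, for all $T$,
\[
\nu\{z:\psi^nz\notin G\text{ for all integers }0\le n\le T\}\le Ce^{-\kappa T}.
\]
\end{lemma}

\begin{proof}
Discard a null set so that the bounds on $b$ and those of Lemma \ref{deriv} hold at all integer times. An \emph{excursion} from $G_k$ is a pair $(z,n)$ such that $z\in G_k$ and $n$ is the first positive integer with $\psi^nz\in G_k$. Fix a metric for the weak topology on probability measures on $Y_1$.

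We claim that there are arbitrarily large $k$ with this property: for every sufficiently long excursion $(z,n)$ from $G_k$, the empirical measure of $\phi^{[0,n]}hz$ has distance at least $1/k$ from $m$.

Suppose not. For every large $k$ choose an excursion $(z_k,n_k)$ with distance less than $1/k$. Take it so long that $k$, $C_k$ and the bound for $b$ on $G_k$ are all $o(n_k)$. By Lemma \ref{limit} and the uniqueness of the model, the $\psi$-segments equidistribute to $\nu$. By Lemma \ref{deriv},
\[
a^u(z_k,n_k)/n_k\to\chi,\qquad a^s(z_k,n_k)/n_k\to-\chi .
\]
An invariant measure over $\nu$ on the bundle of lines in $\xi$ is a convex combination of the two measures carried by the Oseledets directions, and its mean expansion rate determines the weights. Hence the segments, together with their lines $E^u$ and $E^s$, equidistribute to $\nu$ together with its Oseledets lines.

Choose $N$ so that
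\[
w(z)=|a^u(z,N)/N-\chi|+|a^s(z,N)/N+\chi|
\]
has $\nu$-integral less than $\epsilon/100$. This is a bounded continuous function of the point and its two lines. So its mean along the $k$-th segment is less than $\epsilon/100$ for large $k$. By the one-sided Hardy--Littlewood maximal inequalities, the times which are an endpoint of a subinterval of $[0,n_k]$ with $w$-mean greater than $\epsilon/2$ have measure at most $n_k/25$. Also, for some $R$ independent of $k$, we have $\rho\le R$ and $\angle(E^u,E^s)\ge1/R$ for at least nine tenths of the time.

We can thus pick $t\in[n_k/3,2n_k/3]$ which is not such an endpoint and at which these two bounds hold. Whenever $t+s\in[0,n_k]$,
\[
|a^u(\psi^tz_k,s)-\chi s|\le CN+\epsilon|s|/2,
\]
and likewise for $a^s$. For other $s$, use that both ends of the excursion lie in $G_k$ and that $k\le\epsilon n_k/6$. This gives the bound $CN+\epsilon|s|$ for all real $s$. So $\psi^tz_k\in G_{k_0}$ with $k_0$ independent of $k$. Then $\psi^{\lfloor t\rfloor}z_k\in G_{k_1}$ with $k_1$ independent of $k$. For $k\ge k_1$ this contradicts the definition of an excursion, and the claim is proved.

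Take $k$ as in the claim, so large that $G_k$ contains $\psi^{[0,1]}X$ for some piece $X$. Almost every orbit then visits $G_k$ at integer times in both the past and the future. By (A3) and $h_*\nu=m$, the initial points of excursions of length $n$ have measure at most $Ce^{-2\kappa n}$ for some $\kappa>0$. The set in the statement therefore has measure at most $\sum_{n>T}Cne^{-2\kappa n}$.
\end{proof}

\begin{lemma}\label{hyp}
Every ergodic measure of $\psi$ is hyperbolic. In particular, every closed orbit is hyperbolic.
\end{lemma}

\begin{proof}
Otherwise some point $y$ has $\log\|D\psi^t(y)\|=o(t)$. Fix $\delta>0$, let $T$ be large, and put $K=e^{2\delta T}$. The derivative along every subsegment of $\psi^{[0,T]}y$ has norm at most $K$. By Gronwall's inequality, the same holds with $2K$ along any orbit for as long as it stays within $1/(CKT)$ of this segment. Hence the bound $2K$ holds up to time $T$ on the ball of radius $1/(2CK^2T)$ about $y$. This ball has measure at least $e^{-13\delta T}$.

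At a point of $G$ we have $\|D\psi^{T/2}\|\ge e^{(\chi-\epsilon)T/2-k}$. So for small $\delta$ no point of the ball visits $G$ during $[0,T/2]$. If also $13\delta<\kappa/2$, this contradicts Lemma \ref{tail}.
\end{proof}

\begin{lemma}\label{qg}
For all $y\in\tilde Y_2$ and $T\ge0$ we have $d(\bar y,\overline{\psi^Ty})\ge T/C-C$.
\end{lemma}

\begin{proof}
By Lemmas \ref{hyp} and \ref{speed}, every ergodic measure on $Z$ has speed at most one. It follows that for each $\delta>0$
\begin{equation}\label{slow}
\tau(z,t)\le(1+\delta)t+C_\delta\qquad(z\in Z,\ t\ge0).
\end{equation}
Indeed, by \eqref{proj}, a vague limit of empirical measures of longer and longer counterexamples would have mass at most one and would give $\tau(\cdot,1)$ integral at least $1+\delta$.

We may assume that $T$ is a positive integer. The points whose orbits stay within distance $1$ of that of $y$ during $[0,T]$ have measure at least $e^{-CT}$. By Lemma \ref{tail} there is $N$, independent of $y$ and $T$, such that a positive measure set of them visit $G$ at integer times $-n_1$ and $T+n_2$ with $0\le n_i\le NT$. Take a typical such point $z'$.

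Since $b$ is bounded on $G$, the value of $\tau$ between these two visits is at least $n_1+T+n_2-C$. Subtract the two outer segments, using \eqref{slow} with $\delta=1/(4N)$. This leaves $\tau(z',T)\ge T/2-C$. Now apply \eqref{proj}.
\end{proof}

Thus all orbits of $\psi$ project to uniform quasi-geodesics. By the Morse lemma, $\g(y)$ is defined for every $y$, depends continuously on $y$, and passes at bounded distance from $\bar y$. We identify $y$ with $(y,\g(y))$. Then $\Pi:Y_2\to Y_1$ is continuous, and
\[
j(y,t)=\log J(\Pi y,\tau(y,t))
\]
is a continuous additive cocycle with $j(y,t)\ge t/C-C$ for $t\ge0$.

The flow on $\tilde Y_2$ is free and proper. Its orbit space $\cO$ is therefore a smooth surface with area form $d\alpha_2$, homotopy equivalent to $\tilde Y_2$. So it is an open annulus. The map $\g:\cO\to\cG$ is continuous, proper and $\Gamma$-equivariant. By Lemma \ref{speed}(ii),
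\begin{equation}\label{areapres}
\g_*(\area)=L .
\end{equation}

It also induces an isomorphism of fundamental groups. To see this, note that $\Pi$ induces the identity on $\Gamma$. So it changes the standard generators $a_i,b_i$ of $\pi_1(S^*M)$ only by powers of the central fiber class $\zeta$. The product $\prod[a_i,b_i]$ is a nonzero power of $\zeta$, and hence $\Pi$ fixes $\zeta$.

\subsection{Construction of a smooth conjugacy}

\begin{lemma}\label{growth}
For each $\delta>0$ there is $C_\delta$ such that
\[
\|D\psi^t(y)\|\le C_\delta\, e^{j(y,t)+\delta t}\qquad(y\in Y_2,\ t\ge0).
\]
\end{lemma}

\begin{proof}
We first show that $\mult(P)\le\mult(P')$ for each closed $\psi$-orbit $P$, where $P'$ is the closed $\phi$-orbit in its class. By (a), (b) and Lemma \ref{hyp}, each nontrivial class contains exactly one closed $\psi$-orbit. So we may assume that the class of $P$ is that of a primitive element $\gamma$, with oriented axis $o$.

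Let $f$ be the action of $\gamma^2$ on $\cO$. By uniqueness of closed orbits, and because $\gamma$ generates the centralizer of $\gamma^2$, the map $f$ has exactly two fixed points. They correspond to the classes of $\gamma$ and $\gamma^{-1}$. Both are fixed by $\gamma$, so they are saddles of $f$ with positive eigenvalues and have index $-1$. Only the first, $p$, lies in the compact invariant set $K=\g^{-1}(o)$.

We claim that $K=\{p\}$. Since $\g$ is an isomorphism on $\pi_1$, the set $K$ lifts homeomorphically to a compact set $\hat K$ in the universal covering plane of $\cO$, invariant under a lift $\hat f$ of $f$. We use Brouwer's lemma in the form given by Franks \cite[Proposition 1.3]{Fr}: if an orientation preserving homeomorphism of the plane with isolated fixed points has a nonwandering point which is not fixed, then it has a fixed point of positive index.

So every nonwandering point of $\hat f$ is fixed. Every orbit in $\hat K$ therefore tends in both directions to the lift of $p$. A point homoclinic to a saddle is nonwandering, by the inclination lemma, whether or not the intersection is transverse. The claim follows.

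Let $U$ be a small neighbourhood of $p$. Since $\g$ is proper, $\g^{-1}(U')\subset U$ for some small neighbourhood $U'$ of $o$. The points which remain in $U$ for $n$ iterates of $f$ have area comparable to $\mult(P)^{-2n}$. Those which remain in $U'$ for $n$ iterates of $\gamma^2$ have $L$-measure comparable to $\mult(P')^{-2n}$. By \eqref{areapres}, $\mult(P)\le\mult(P')$.

The value of $j$ over one period of $P$ is $\log\mult(P')$. Every ergodic measure is hyperbolic, so we can close long generic segments by (P2). We conclude that its positive exponent is at most its integral of $j(\cdot,1)$. Hence the continuous subadditive cocycle $\log\|D\psi^t\|-j(\cdot,t)$ has nonpositive growth rate for every ergodic measure. The uniform growth rate of such a cocycle is the supremum of its rates over ergodic measures \cite{Sc}. This proves the lemma.
\end{proof}

\begin{lemma}\label{anosov}
The flow $\psi$ is Anosov.
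\end{lemma}

\begin{proof}
A linear flow on a vector bundle over a compact chain recurrent base is hyperbolic if it has no nonzero bounded orbit \cite{Se}. Since $\psi$ preserves volume, it suffices to exclude a nonzero $u\in\xi_y$ with $|D\psi^tu|\le1$ for all $t\in\R$. We will show that such a vector forces too large an area of orbits to follow the orbit of $y$.

Let $N$ be large and $\delta=1/24$. Put $J_n=e^{j(y,n)}$, and let $T$ be the first positive integer with $J_T\ge N$. Then $T=O(\log N)$ and $C^{-1}\le J_n\le CN$ for $0\le n\le T$. In exponential charts along the orbit of $y$, the time-one map has the form $x_{n+1}=A_nx_n+O(|x_n|^2)$. Lemma \ref{growth}, applied with a sufficiently small parameter, gives
\[
\|A_{n-1}\cdots A_i\|\le CN^\delta J_n/J_i\qquad(0\le i\le n\le T).
\]

Take $x_0=su+w_0\in\xi_y$ with $s^2\le N^{-1-4\delta}$ and $|w_0|\le N^{-1-4\delta}$. Write $x_n=sD\psi^nu+w_n$. We claim that
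\[
|w_n|\le N^{-1-2\delta}J_n\qquad(0\le n\le T).
\]
Indeed, if this holds before step $n$, variation of constants gives
\[
|w_n|\le CN^\delta J_n\Bigl(|w_0|+\sum_{i<n}\frac{s^2+N^{-2-4\delta}J_i^2}{J_i}\Bigr)
\le C(\log N)\,N^{-1-3\delta}J_n ,
\]
which suffices for large $N$. In particular $|x_n|\le|s|+CN^{-2\delta}$ stays small.

The same argument applies to $\psi^{-1}$, up to the first integer $T'$ with $j(\psi^{-T'}y,T')\ge\log N$. So all these points follow the orbit of $y$ closely during $[-T',T]$. They fill a region of $\cO$ of area at least
\[
C^{-1}N^{-\frac32(1+4\delta)}=C^{-1}N^{-7/4}.
\]
Their geodesics pass at bounded distance from $\overline{\psi^{-T'}y}$ and then from $\overline{\psi^Ty}$. By (A2) these geodesics have $L$-measure at most $CN^{-2}$. For large $N$ this contradicts \eqref{areapres}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{dyn}]
Both flows are now Anosov, and we can finish as in \cite{BH}. Applying (A1) to both gives an orbit equivalence inducing the identity on $\Gamma$. By (b), corresponding closed orbits have equal periods. By the Liv\v sic theorem, the equivalence can be moved along orbits to a time-preserving conjugacy $F$ \cite[Section 19.2]{KH}.

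A conjugacy between smooth contact Anosov flows in dimension three is smooth; see \cite{FO,LM}, or \cite[Corollary H]{GS}. It preserves the Reeb field and the contact plane $E^s\oplus E^u$. Hence $F^*\alpha_2=\alpha_1$.
\end{proof}

\subsection{Extension to a Hamiltonian diffeomorphism}\label{ext}

We return to $W_1,W_2,\Phi$ and $\eta$ as in Lemma \ref{floer}, taking $\eta=0$ if $\Phi$ is exact. The domain $W_1+\eta$ need not be star-shaped, so we first correct it.

\begin{lemma}\label{translate}
A compactly supported Hamiltonian diffeomorphism takes $W_1+\eta$ to a domain $W_1'\in\mathcal M$ with marked length spectrum $\ell_1(c)+\eta(c)$.
\end{lemma}

\begin{proof}
If $\eta=0$, take $W_1'=W_1$. In general let $\alpha=\lambda|_{\p W_1}$, with Reeb field $X$, and write $\eta$ also for its pull-back. By Lemma \ref{floer}, $\ell_1(c)+\eta(c)$ is the period of an orbit on $\p W_2$ in the class $c$. It is therefore at least a fixed multiple of the hyperbolic length of $c$, and so at least $\ell_1(c)/C$.

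By (A3), the function $1+\eta(X)$ has integral at least $1/C$ for every invariant probability measure. Its average over a sufficiently long time is thus positive everywhere. This average equals $1+\eta(X)+du(X)$ for a smooth function $u$. Hence
\[
\alpha_s=\alpha+s(\eta+du),\qquad 0\le s\le1,
\]
are contact forms. Their Reeb flows are time changes of that of $\alpha$, so they are Anosov, and their periods are $\ell_1(c)+s\eta(c)$.

By Gray's theorem there is a smooth family of embeddings $i_s:\p W_1\to T^*M$, starting at the inclusion, such that $i_s^*\lambda=\alpha_s$ and each image bounds a star-shaped domain. Let $W_1'$ be the domain for $s=1$.

The translated embeddings $\iota_s=i_s-s\eta$ pull $\lambda$ back to $\alpha$ plus an exact form. So $\iota_s^*\bigl(d\lambda(\dot\iota_s,\cdot)\bigr)$ is exact. Extend a primitive to a compactly supported function on $T^*M$, choosing its normal derivative so that its differential equals $d\lambda(\dot\iota_s,\cdot)$ along the image. These functions define a Hamiltonian isotopy which induces $\iota_s$, and so takes $W_1$ to $W_1'-\eta$. Conjugate it by the translation by $\eta$.
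\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Collars of $\p W_1$ and $\p W_2$ give two interlaced bases of neighbourhoods of the end of the same open manifold. So $\Phi$ induces a homotopy equivalence of the boundaries, compatible with our identification of classes. By Waldhausen's theorem \cite{Wa} and Perelman's proof of the Poincar\'e conjecture, it is homotopic to a diffeomorphism. We may thus regard $\lambda_2|_{\p W_2}$ as a form on $S^*M$.

The contact forms on $\p W_1'$ and $\p W_2$ satisfy (a) and (b), by Lemmas \ref{floer} and \ref{translate}. By Stokes' theorem they have equal volumes. Theorem \ref{dyn} gives a diffeomorphism $F':\p W_1'\to\p W_2$ with $F'^*\lambda_2=\lambda$. Compose it with the restriction of the symplectomorphism $W_1\to W_1'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Nielsen's theorem, the action of $\Phi$ on $\pi_1(M)$ is that of a diffeomorphism $f$ of $M$. Replacing $W_1$ by $f_\#(W_1)$, we may assume that it is trivial. Identify $\p W_1'$ and $\p W_2$ with $S^*M$ by radial projection. As above, Theorem \ref{dyn} gives a diffeomorphism $F':\p W_1'\to\p W_2$ which preserves $\lambda$ and acts trivially on $\pi_1(M)$. In particular $W_2\in\mathcal M$.

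Viewed on $S^*M$, the map $F'$ is a coorientation preserving contactomorphism. Giroux and Massot \cite{GM} proved that cotangent lift is an isomorphism from the mapping class group of $M$ onto the contact mapping class group of $S^*M$. Hence $F'$ is contact isotopic to the identity.

Such an isotopy lifts to a homogeneous Hamiltonian isotopy of the complement of the zero-section. Its final map takes $\p W_1'$ to $\p W_2$, because $F'$ preserves $\lambda$. Cut off the Hamiltonian outside a neighbourhood of the compact set swept out by $\p W_1'$. We obtain a compactly supported Hamiltonian diffeomorphism of $T^*M$ taking $W_1'$ to $W_2$. Its composition with the map of Lemma \ref{translate} is the required $\Psi$.
\end{proof}

\end{document}
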